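\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Smoothing cones over locally homogeneous closed 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask which four dimensional cones are limits of smooth 4-manifolds with nonnegative Ricci curvature. For a cone over a closed locally homogeneous 3-manifold, we find that this happens exactly when the link has $\Ric\geq 2$. We answer a question of S. Zhou on round links, and we show that every flat cone $\R^4/\Gamma$ with an isolated singularity is such a limit. It follows that every compact Riemannian 4-orbifold with isolated singularities is a noncollapsed limit of smooth manifolds, with an arbitrarily small loss in the lower Ricci bound.
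\end{abstract}

\section*{0. Introduction}

The tangent cones of a noncollapsed limit of manifolds with a lower Ricci bound are metric cones \cite{CC}. In dimension four, Bru\`e, Pigati and Semola \cite{BPS} prove that the link of such a cone is homeomorphic to a spherical space form $S^3/\Gamma$, and they ask whether every $\Gamma$ occurs. Zhou \cite{Z} shows that it does, provided that the link is taken small enough. He defines $\delta_\Gamma\in(0,1]$ as the supremum of those $\delta$ for which some complete 4-manifold with $\Ric\geq0$ is asymptotic to the cone over the round $S^3/\Gamma$ of radius $\delta$. He then asks for the value of $\delta_\Gamma$, and in particular for which groups it equals $1$ (\cite{Z}, Question 1.2). As he notes, Ricci-flat examples give $\delta_\Gamma=1$ when $\Gamma\subset SU(2)$ \cite{Kr} and for one special family of cyclic groups (\cite{Su}, \cite{W}). These do not cover, for instance, the lens space $L(5,2)$.

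The value $1$ is the one that matters for orbifolds, whose tangent cones are flat. Ozuch \cite{O} shows that some Einstein 4-orbifolds are not limits of smooth Einstein manifolds. We find that there is no such obstruction if only a lower Ricci bound is imposed. Write $C(N,h)$ for the cone $dr^2+r^2h$ over a closed connected locally homogeneous 3-manifold $(N,h)$. Our results are:
(a) if $h$ does not have constant curvature $1$, then $C(N,h)$ is the asymptotic cone of a complete smooth 4-manifold with $\Ric>0$ if and only if $\Ric(h)\geq2h$, so that $\delta_\Gamma=1$ for every $\Gamma$;
(b) for all $h$, the cone is a noncollapsed limit of complete smooth 4-manifolds with $\Ric\geq0$ if and only if $\Ric(h)\geq 2h$; and
(c) every compact 4-orbifold with isolated singularities and $\Ric\geq K$ is a noncollapsed limit of closed smooth 4-manifolds with $\Ric\geq K-\frac1i$, $i\to\infty$.

We follow the approach of Isenberg, Jackson and Lu \cite{IJL}: work in a frame in which diagonal metrics have diagonal Ricci tensor, and study the resulting ordinary differential equations. We apply it to the Ricci flow of the link, where it gives a monotone quantity, and to the radial direction of the cone. This reduces the problem to round links. We fill those with explicit Ricci-flat metrics whose cone angles along compact surfaces are at most $2\pi$. A small conformal change makes their Ricci curvature positive, and after that the angles can be opened.

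Several ingredients come from earlier work. Ricci-flat metrics with such cone angles are constructed on all minimal resolutions of $\mathbb{C}^2/\Gamma$ by de Borbon and Spotti \cite{dBS}; we need only the explicit ones of \cite{EH} and \cite{GH}. Spreading positive Ricci curvature by conformal changes goes back to Aubin and Ehrlich (\cite{Au}, \cite{E}), and interpolating between metrics with the same 1-jet to Gao and Yau \cite{GY}. Slowly varying links are used by Perelman \cite{P} and by Colding and Naber \cite{CN}. The reduction of noncyclic groups to cyclic ones by a single blow-up is as in \cite{Z}.

In section 1 we list the groups, the diagonal metrics and the Ricci-flat models. In section 2 we fill every round link. In section 3 we use the Ricci flow to treat the remaining links, and we prove (a), (b) and (c).

\section*{1. Spherical space forms and their models}

\subsection*{1.1 List of cases}

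Throughout, $\Gamma$ is a finite subgroup of $O(4)$ acting freely on $S^3$, and $g_S$ is the metric of curvature $1$ on $S^3$ or on $S^3/\Gamma$. After conjugation in $O(4)$ we may assume $\Gamma\subset U(2)$ (\cite{S}, \S4; see also the appendix of \cite{Z}). Let $\Z_k$ be the group of scalar matrices in $\Gamma$. There are two classes.

\medskip
\begin{tabular}{l@{\hspace{20pt}}l@{\hspace{20pt}}l@{\hspace{20pt}}l}
Class & Group $\Gamma$ & Model & Cone angles\\[2pt]
A & cyclic & Gibbons--Hawking & $2\pi\beta_j$ along a chain of spheres\\[2pt]
B & noncyclic & Eguchi--Hanson & $4\pi/k$ along one sphere
\end{tabular}
\medskip

\noindent In class B the number $k$ is even. Indeed, an abelian $\Gamma$ embeds in $U(1)$ by one of its eigenvalues, so it is cyclic. Hence in class B the group $\Gamma/\Z_k\subset SO(3)$ is noncyclic and has even order. So $\Gamma$ contains an involution, which must be $-1$ because the action is free.

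\subsection*{1.2 Diagonal metrics}

Let $X_1,X_2,X_3$ be left-invariant fields on $S^3=SU(2)$ with
\[
[X_2,X_3]=X_1,\qquad [X_3,X_1]=X_2,\qquad [X_1,X_2]=X_3,
\]
and let $\theta_i$ be the dual forms. Every left-invariant metric can be written as $h=A\theta_1^2+B\theta_2^2+C\theta_3^2$ in such a frame \cite{Mi}, and $g_S$ corresponds to $A=B=C=\frac14$. Put $a=B+C-A$, $b=A+C-B$ and $c=A+B-C$. The Ricci tensor of $h$ is diagonal, with eigenvalues
\[
\lambda_1=\frac{bc}{2ABC},\qquad \lambda_2=\frac{ac}{2ABC},\qquad \lambda_3=\frac{ab}{2ABC}. \tag{1}
\]

We use metrics of the form
\[
g=f^2\Bigl(\frac{d\tau^2}{\Phi(\tau)}+h_\tau\Bigr),\qquad f=e^\tau,\qquad h_\tau=\sum_i e^{2u_i(\tau)}\theta_i^2, \tag{2}
\]
with $u_1+u_2+u_3$ constant. The automorphisms which change the signs of two of the $X_i$ are isometries of $g$, so $\Ric(g)$ is diagonal. Let primes denote derivatives in the arclength $df/\sqrt\Phi$, and put $\kappa_i=f'/f+u_i'$. The eigenvalues of $\Ric(g)$ are $-\sum(\kappa_i'+\kappa_i^2)$ and $\lambda_if^{-2}-\kappa_i'-\kappa_i\sum\kappa_j$. With dots for derivatives in $\tau$, these become
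\[
\begin{aligned}
f^2\Ric_{00}&=-\tfrac32\dot\Phi-\Phi\sum_i\dot u_i^2,\\
f^2\Ric_{ii}&=\lambda_i-2\Phi-\tfrac12\dot\Phi-\Phi(\ddot u_i+2\dot u_i)-\tfrac12\dot\Phi\dot u_i .
\end{aligned} \tag{3}
\]

A \textbf{$\delta$-cap} for $\Gamma$ is a compact connected Riemannian 4-manifold with $\Ric>0$ whose boundary $S^3/\Gamma$ has a closed collar on which
\[
g=\frac{df^2}{\Phi}+f^2g_S,\qquad \delta^2<\Phi<1, \tag{4}
\]
with $f$ increasing towards the boundary. By (3), we have $\dot\Phi<0$ on the collar.

\subsection*{1.3 Ricci-flat models}

\textbf{A}. Let $\Gamma$ be generated by $\operatorname{diag}(e^{2\pi i/n},e^{2\pi iq/n})$ with $\gcd(n,q)=1$. The torus acting on $\mathbb{C}^2/\Gamma$ is $T=\R^2/2\pi\Lambda$, with coordinates $\varphi_1,\varphi_2$, where $\Lambda=\Z^2+\Z(\frac1n,\frac qn)$. Take the convex hull of the nonzero points of $\Lambda$ in the closed first quadrant. Let
\[
w_0=(0,1),\ w_1,\ \dots,\ w_m,\ w_{m+1}=(1,0)
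\]
be the points of $\Lambda$ on its compact edges, in order. Any two consecutive ones form a basis of $\Lambda$ (\cite{F}, \S2.6). They lie on or below the segment from $w_0$ to $w_{m+1}$, so
\[
w_j=\beta_jv_j,\qquad v_j=(t_j,1-t_j),\qquad 0<\beta_j\leq1,
\]
where $0=t_0<\dots<t_{m+1}=1$ and $\beta_0=\beta_{m+1}=1$.

Put $n_j=t_j-t_{j-1}$ and choose $z_1>\dots>z_{m+1}$. Let $(\rho,\varphi,z)$ be cylindrical coordinates on $\R^3$, and let $r_j$ be the distance to $p_j=(0,0,z_j)$. Set
\[
V=\sum_j\frac{n_j}{2r_j},\qquad H=\sum_j\frac{n_j(z-z_j)}{2r_j},\qquad \omega=\tfrac12(d\varphi_1-d\varphi_2)+H\,d\varphi .
\]
With $\varphi=\varphi_1+\varphi_2$, the model is the $T$-invariant metric
\[
g=V^{-1}\omega^2+V(d\rho^2+\rho^2d\varphi^2+dz^2) \tag{5}
\]
on the product of the half plane $\{\rho>0\}$ with $T$. It is hyperk\"ahler, hence Ricci-flat \cite{GH}.

The points $p_j$ cut the axis $\rho=0$ into closed intervals $I_0,\dots,I_{m+1}$, numbered from the top. The $j$-th \textbf{chart} is given by
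\[
\rho=R_1R_2,\qquad z-z_j=\tfrac12(R_1^2-R_2^2),\qquad (\varphi_1,\varphi_2)=\alpha_1v_j+\alpha_2v_{j-1}.
\]
Here $(R_1,\alpha_1)$ and $(R_2,\alpha_2)$ are polar coordinates on $\R^2\times\R^2$, from which we remove the points over $I_l$ for $l\neq j-1,j$. The periods of the angles play no role for $T$-invariant tensors. Such a tensor is called smooth for the list $(v_j)$ if it extends smoothly in every chart. Smoothness over the interior of $I_j$ depends only on $v_j$.

We use the same definition when some of the $v_j$ are replaced by $w_j$. For the list $(w_j)$ the $\alpha_i$ are genuine angles on $T$, and the charts form a smooth 4-manifold $M_\Gamma$. On $M_\Gamma$ the model has cone angle $2\pi\beta_j$ along the surface over $I_j$.

\vskip .3cm
\textbf{B}. The model is the Eguchi--Hanson metric \cite{EH},
\[
g=\frac{dr^2}{1-r^{-4}}+\frac{r^2}{4}\bigl(\theta_1^2+\theta_2^2+(1-r^{-4})\theta_3^2\bigr),\qquad r>1,
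\]
which we place on $(1,\infty)\times S^3/\Z_k$. It is Ricci-flat and $U(2)$-invariant, and $X_3$ generates the scalars. For $k=2$ it extends smoothly over a sphere at $r=1$. As charts we take local trivializations of the normal bundle of this sphere, in which $X_3$ is the derivative in the normal polar angle. On $S^3/\Z_k$ the field with period $2\pi$ is $\beta X_3$, where $\beta=2/k\leq1$. Replacing $X_3$ by $\beta X_3$ gives charts for the plane bundle associated with $S^3/\Z_k\to\mathbb{C}P^1$.

\vskip .3cm
Below, ``invariant'' refers to $T$ in class A and to $U(2)$ in class B. For a function $F$ we write $P(F)=2\nabla^2F+(\Delta F)g$. In dimension four,
\[
\Ric(e^{-2\varepsilon F}g)=\Ric(g)+\varepsilon P(F)+2\varepsilon^2\bigl(dF^2-|dF|^2g\bigr). \tag{6}
\]

\begin{proposition}
In both classes the model $g$ is smooth in its charts, and:

(i) its end is the complement of a ball in $\R^4/\Gamma$ (in $\R^4/\Z_k$ for class B), with the standard action, and $\partial^l(g-g_0)=O(r^{-2-l})$ for the Euclidean metric $g_0$ and radius $r$;

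(ii) there is an invariant function $F_0$, smooth in the charts, with $P(F_0)>0$.
\end{proposition}

\begin{proof}
In class B, (i) is clear. The Hessian of $F_0=r^2$ has eigenvalues $2(1\pm r^{-4})$, each twice, which gives (ii).

In class A, we compute in the $j$-th chart. Put $R^2=R_1^2+R_2^2=2r_j$ and $\vartheta=R_1^2d\alpha_1-R_2^2d\alpha_2$. Then
\[
V=\frac{W}{R^2},\qquad \omega=\frac{n_j\vartheta}{R^2}+\sigma,\qquad d\rho^2+\rho^2d\varphi^2+dz^2=R^2g_0-\vartheta^2 .
\]
Here $W=n_j+R^2V_0$, the function $V_0$ is smooth, and $\sigma$ is a smooth multiple of the smooth form $\rho^2d\varphi$. Hence
\[
g=Wg_0+W^{-1}\bigl(-V_0(n_j+W)\vartheta^2+2n_j\vartheta\sigma+R^2\sigma^2\bigr),
\]
which is smooth. On the end we use $\rho=R_1R_2$, $z=\frac12(R_1^2-R_2^2)$ and $\alpha_i=\varphi_i$. The same formula holds there with $\sum n_j=1$ in place of $n_j$, and with $V_0=O(R^{-4})$ and $|\sigma|=O(R^{-3})$. This gives (i).

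The Euclidean coordinates $x_i$ on $\R^3$ are locally defined moment maps of the triholomorphic Killing field $Z$ of (5), whose dual form is $V^{-1}\omega$. They are harmonic, and $|dx_i|^2=V^{-1}$. The Hessian of a unit linear function of $x$ is, up to sign, $\nabla Z$ composed with an orthogonal complex structure. From $d\omega=\pm*dV$ we find that its operator norm is $|\nabla V|/(2V^2)$, where $\nabla V$ is the Euclidean gradient. Since $\rho|\nabla V|\leq V$, we get
\[
\nabla^2\rho^2\geq-V^{-1}g,\qquad \Delta\rho^2=4V^{-1},\qquad P(\rho^2)\geq2V^{-1}g .
\]
So $P(\rho^2)$ is nonnegative, and it is positive except at the $p_j$. At $p_j$ the function $r_j=R^2/2$ has positive definite Hessian. Thus $F_0=\rho^2+\eta\sum\chi_jr_j$ satisfies (ii), where $\chi_j$ is an invariant cutoff equal to $1$ near $p_j$ and $\eta>0$ is small.
\end{proof}

\section*{2. Caps for the spherical space forms}

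Our strategy is to make the Ricci curvature of the model positive, then to open its cone angles, and finally to remove any orbifold points that remain. Only the first step lowers $\Phi$ on the collar, and it does so by as little as we wish. We carry out the three steps and then apply them to classes A and B.

\subsection*{2.1 Making the Ricci curvature positive}

\begin{proposition}
Let $0<\delta<1$. On a compact region of the model, bounded by a level set of $r$ in the end, there is an invariant metric which is smooth in the charts, has $\Ric>0$, and has a collar of the form (4).
\end{proposition}

\begin{proof}
Let $\chi(r)$ be smooth and nondecreasing, zero exactly for $r\leq R$, and equal to $1$ for $r\geq R+1$. Put $t=\chi\cdot(1-1/r)$, so that $t'\geq t/r^2$. Let $F_1(r)$ vanish for $r\leq R$ and satisfy $F_1'=t/r$, and extend it by zero over the rest of the model. Using Proposition 1(i), we compute
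\[
P(F_1)=\frac{t'}{r}(3dr^2+r^2g_S)+4t\,g_S+O\bigl(r^{-2}(t'/r+t/r^2)\bigr).
\]
The error is $O(t'r^{-2})$. So if $R$ is large, then
\[
P(F_1)\geq\frac{t'}{2r}\,g+4t\,g_S\qquad\text{for }r\geq R .
\]
Let $\chi_1(r)$ be a cutoff which equals $1$ inside $r=R+1$ and vanishes for $r\geq R+2$. For small $\eta>0$ the function $F=F_1+\eta\chi_1F_0$ has $P(F)>0$ everywhere.

For $r\geq R+2$ we have $t'=r^{-2}$, and the last term of (6) equals $-2\varepsilon^2t^2g_S+O(\varepsilon^2r^{-4})$. Hence we can fix $\varepsilon\in(0,1-\delta)$ so small that $\Ric(e^{-2\varepsilon F}g)$ is positive everywhere and is at least $\frac{\varepsilon}{4}r^{-3}g$ for $r\geq R+2$.

Now replace $g$ by $g_0+\chi_2(r/L)(g-g_0)$, where $\chi_2=1$ on $(0,1]$ and $\chi_2=0$ on $[2,\infty)$. By (6), this changes the Ricci tensor by $O(r^{-4})$ on $r\geq L$, uniformly in $L$. So positivity is kept if $L$ is large. On $2L\leq r\leq3L$ the new metric is $e^{-2\varepsilon F_1}(dr^2+r^2g_S)$. This has the form (4) with $f=re^{-\varepsilon F_1}$ and $\Phi=(1-\varepsilon t)^2$. We cut at $r=3L$.
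\end{proof}

\subsection*{2.2 Opening a cone angle}

Let $E$ be the compact surface over $I_j$, $1\leq j\leq m$, in class A, or the sphere $r=1$ in class B. Let $Y$ be the Killing field $v_j$ or $X_3$ which vanishes on $E$. In class A we allow other $v_l$ to have been replaced by $w_l$ already.

\begin{proposition}
Suppose that an invariant metric $g$ is smooth in the charts and has $\Ric>0$. Let $0<\beta\leq1$. Then $g$ can be changed in an arbitrarily small neighborhood of $E$ to an invariant metric with $\Ric>0$ which is smooth in the charts obtained by replacing $Y$ with $\beta Y$.
\end{proposition}

\begin{proof}
We may assume $\beta<1$. Cover $E$ by finitely many charts, with normal polar coordinates $(R,\alpha)$ and coordinates $y^1,y^2$ along $E$, so that $Y=\partial_\alpha$. Put
\[
u=|Y|,\qquad \Theta=g(Y,\cdot)/u^2,\qquad \Omega=d\Theta,\qquad g=\bar g+u^2\Theta^2 .
\]
Apply Whitney's theorem on even functions to the components of $g$ along a normal line. It shows that $g$ is the sum of a multiple of $dR^2+R^2d\alpha^2$ and a quadratic form in $R\,dR$, $R^2d\alpha$, $dy^1$, $dy^2$, with all coefficients smooth in $(R^2,y)$.

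It follows that $u^2/R^2$ is smooth and positive. Also $\Theta=d\alpha+\mathcal{A}$, where $\mathcal{A}$ is a combination of $R\,dR,dy^1,dy^2$ with coefficients smooth in $(R^2,y)$. Finally, $\bar g$ is a smooth metric in $(R,y)$ which is invariant under $R\mapsto-R$. So $\Ric(\bar g)$, $\Omega$ and $\operatorname{div}\Omega$ are bounded near $E$, and $i_{\bar\nabla u}\Omega=O(u)$.

For $e=Y/u$ and $X$ orthogonal to $Y$, the submersion formulas give
\[
\begin{aligned}
\Ric(X,X)&=\Ric_{\bar g}(X,X)-u^{-1}\bar\nabla^2u(X,X)-\tfrac12u^2|i_X\Omega|^2,\\
\Ric(e,e)&=-u^{-1}\bar\Delta u+\tfrac14u^2|\Omega|^2,\\
\Ric(e,X)&=\pm\tfrac12\bigl(u\operatorname{div}\Omega+3\,i_{\bar\nabla u}\Omega\bigr)(X).
\end{aligned} \tag{7}
\]
The first line shows that $u^{-1}\bar\nabla^2u$ is bounded near $E$.

On the component of $\{u<u_0\}$ containing $E$, with $u_0$ small, we set
\[
\tilde g=\bar g+\psi^2u^2\Theta^2,\qquad \psi(u)=\exp\int_{\log u}^\infty\xi(\tau)\,d\tau .
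\]
Here $0\leq\xi\leq1$ has compact support in $\tau<\log u_0$, and $\int\xi=\log(1/\beta)$. Thus $\psi=1$ near $u=u_0$ and $\psi=1/\beta$ near $E$. We compute
\[
\frac{\bar\nabla^2(\psi u)}{\psi u}=(1-\xi)\frac{\bar\nabla^2u}{u}-(\xi+\dot\xi-\xi^2)\frac{du^2}{u^2}.
\]
Apply (7) to both metrics. In corresponding orthonormal frames we get
\[
\Ric(\tilde g)=\Ric(g)+\frac{\xi+\dot\xi-\xi^2}{u^2}\bigl(du^2+|du|^2(e^\flat)^2\bigr)+O(\xi+u), \tag{8}
\]
where the implied constant depends only on $g$ and $\beta$. Near $E$ we have $\Ric(g)\geq c_1g$ with $c_1>0$. Fix $u_0$ and $\eta\leq\frac12$ so small that the last term of (8) is at most $c_1/3$ whenever $\xi\leq\eta$.

To choose $\xi$, take a smooth function $\xi_0:\R\to[0,\eta]$ which vanishes near $-\infty$, is a multiple of $e^{-\tau/2}$ near $+\infty$, and satisfies $\dot\xi_0\geq-\xi_0/2$ and $\int\xi_0=2\log(1/\beta)$. Take a cutoff $\chi$ equal to $1$ for $\tau\leq\log u_0-2$ and to $0$ for $\tau\geq\log u_0-1$. For large $L$ put $\xi=\gamma\chi(\tau)\xi_0(\tau+L)$, where the constant $\gamma\in(0,1)$ is determined by $\int\xi=\log(1/\beta)$.

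For $\tau\leq\log u_0-2$ we have $\xi+\dot\xi-\xi^2\geq\xi(\frac12-\eta)\geq0$. On the remaining interval, $\xi\to0$ in $C^1$ as $L\to\infty$. So for large $L$, (8) gives $\Ric(\tilde g)\geq\frac{c_1}{3}\tilde g$ off $E$.

It remains to check smoothness. Away from $E$ it is clear, also along the neighboring surfaces in class A. The new charts have the angle $\alpha'=\alpha/\beta$, and near $E$
\[
\tilde g=\bar g+u^2(d\alpha'+\mathcal{A})^2+2(\beta^{-1}-1)\,u^2d\alpha'\,\mathcal{A}+(\beta^{-2}-1)u^2\mathcal{A}^2 .
\]
The first two terms are $g$ with $\alpha$ renamed $\alpha'$. The other two are smooth, because $u^2d\alpha'$ and $\mathcal{A}$ are smooth. The Ricci bound extends to $E$ by continuity. The construction is invariant, since $Y$ is central.
\end{proof}

\subsection*{2.3 Removing an orbifold point}

\begin{proposition}
Let $p$ be an isolated singular point of a Riemannian 4-orbifold, with group $\Gamma$, and suppose $\Ric>K$ near $p$. Assume that $\Gamma$ has a $\delta$-cap for every $\delta<1$. Then for any $\varepsilon>0$ we can replace a neighborhood of $p$ inside $B(p,\varepsilon)$ by a smooth manifold of diameter and volume less than $\varepsilon$, keeping $\Ric>K$. The metric is unchanged outside $B(p,\varepsilon)$, and it changes by a factor of at most $1+\varepsilon$ outside the replaced neighborhood.
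\end{proposition}

\begin{proof}
Choose $\kappa>0$ with $3\kappa>K$. In normal coordinates on a uniformizing chart, let $g_1$ be the metric of constant curvature $2\kappa$. Then $\partial^l(g_1-g)=O(r^{2-l})$ for $l\leq2$. Given $\eta,r_0>0$, there is a cutoff $\chi(r)$, equal to $1$ near $0$ and to $0$ for $r\geq r_0$, with $|r\chi'|+|r^2\chi''|\leq\eta$. We compute
\[
\Ric\bigl(g+\chi(g_1-g)\bigr)=(1-\chi)\Ric(g)+\chi\Ric(g_1)+O(\eta+r_0).
\]
So for small $\eta$ and $r_0$ we keep $\Ric>K$, with a $C^0$-small change of the metric. Near $p$ the metric is now $df^2/(1-2\kappa f^2)+f^2g_S$.

For a metric $df^2/\Phi+f^2g_S$ put $\Psi=\Phi+\kappa f^2$. By (3), it has $\Ric\geq3\kappa$ wherever $\Psi$ is nonincreasing and $\Psi\leq1$. Near $p$ we have $\Psi=1-\kappa f^2$. Fix a small $f_1$ in this region, with $4\kappa f_1^2<1$, and take a $\delta$-cap with $\delta^2=1-\kappa f_1^2$.

Scale the lengths in the cap by a small factor. Then the cap has $\Ric>K$, and on its collar $f<f_1$, $\delta^2<\Psi<1$, and $\Psi$ is strictly decreasing. So $\Psi$ extends from the collar to a smooth decreasing function which equals $1-\kappa f^2$ near $f=f_1$. On this neck $\Phi>\frac12$. We replace the ball $\{f\leq f_1\}$ by the union of the cap and the neck. Its diameter and volume are small when $f_1$ and the scaling factor are small.
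\end{proof}

\subsection*{2.4 The two classes}

\begin{proposition}
Every $\Gamma$ has a $\delta$-cap for every $\delta\in(0,1)$.
\end{proposition}

\begin{proof}
\textbf{A}. Apply Proposition 2 to the model (5). Then apply Proposition 3 with $Y=v_j$ and $\beta=\beta_j$, for $j=1,\dots,m$ in turn. Since $v_0=w_0$ and $v_{m+1}=w_{m+1}$, the resulting metric is smooth for the list $(w_j)$. So it is a smooth metric on a compact region of $M_\Gamma$. It has $\Ric>0$, and its collar has not been changed.

\textbf{B}. Apply Proposition 2 to the Eguchi--Hanson model, and then Proposition 3 with $\beta=2/k$. We obtain a $U(2)$-invariant $\delta$-cap for $\Z_k$, on a disc bundle over $\mathbb{C}P^1$. The group $\Gamma/\Z_k$ acts on it by isometries. The action is free off the zero section, because $\Gamma$ acts freely on $S^3$. On the zero section it is a faithful action by rotations. So only finitely many points have nontrivial stabilizers, and these stabilizers are cyclic.

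The quotient is therefore an orbifold with $\Ric>0$, with a collar (4) over $S^3/\Gamma$, and with finitely many isolated singular points whose groups are in class A. We remove them by Proposition 4 with $K=0$.
\end{proof}

\section*{3. The Ricci flow of the link and the smoothing of cones and orbifolds}

In this section $(N,h)$ is a closed connected locally homogeneous 3-manifold. If $\Ric(h)>0$, then its universal cover is compact and homogeneous \cite{Si}. So the cover is $SU(2)$ with a left-invariant metric (see \cite{IJ}), and we write this metric as in \S1.2.

\subsection*{3.1 The Ricci flow of the link}

The flow keeps the metric diagonal (\cite{IJ}; \cite{IJL}, case A10), and the equations are
\[
\frac{dA}{dt}=-2\lambda_1A,\qquad \frac{dB}{dt}=-2\lambda_2B,\qquad \frac{dC}{dt}=-2\lambda_3C. \tag{9}
\]
The normalized flow is known to converge to a round metric \cite{IJ}. We also need to know that the lower Ricci bound improves along the way.

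\begin{proposition}
Suppose that $\Ric(h)\geq2h$ and that $h$ does not have constant curvature $1$. Then there are $c_0>0$ and a smooth path $h_s$, $0\leq s\leq1$, of metrics on $N$ with $h_0=h$ such that:

(i) the lifts of the $h_s$ are diagonal in one frame, with $ABC$ constant;

(ii) near $s=1$ the metric $h_s$ is independent of $s$ and has constant curvature; and

(iii) $\Ric(h_s)\geq(2+c_0s)h_s$.
\end{proposition}

\begin{proof}
If $h$ has constant curvature, we take the constant path. Otherwise arrange that $A\leq B\leq C$. This order is preserved by (9), since the sets $A=B$ and $B=C$ are invariant. By (1), we have $a\geq b\geq c>0$, and the least Ricci eigenvalue is $\lambda_1$.

Consider the scale-invariant quantity $Q=\lambda_1(ABC)^{1/3}$. From (1) and (9) we compute
\[
2ABC\,\frac{d}{dt}\log(bc)=-(b+c)^2+\frac{a(a+b+c)(b-c)^2}{bc}
\]
and $2ABC\,\frac{d}{dt}\log(ABC)=-2(ab+ac+bc)$. Hence
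\[
2ABC\,\frac{d}{dt}\log Q=\frac43\bigl(b(a-c)+c(a-b)\bigr)+\Bigl(\frac{a(a+b+c)}{bc}-1\Bigr)(b-c)^2 . \tag{10}
\]
The right side is positive unless $a=b=c$. In particular, $c$ stays positive.

Normalize the flow so that $ABC=\frac18(a+b)(a+c)(b+c)$ is constant. Then $\lambda_1$ increases, with positive derivative. The product $bc$ is bounded below, so $a$ is bounded above, and the solution stays in a compact set. By (10), it converges to the round metric $a=b=c$.

We follow the normalized flow up to a large time, and then move to the round metric along a straight segment in $(\log A,\log B,\log C)$. If the time is large enough, the least Ricci eigenvalue exceeds $2$ on this segment. Every isometry of the lift of $h$ preserves the flow and its limit, hence also the segment. So the path descends to $N$.

Parametrize the path smoothly, with $s$ equal to the flow time near $s=0$, and so that it is stationary near the corner and near $s=1$. Then (iii) holds near $s=0$ by (10), and elsewhere by compactness.
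\end{proof}

\subsection*{3.2 Cones}

\begin{proposition}
(i) Suppose that $\Ric(h)\geq2h$ and that $h$ does not have constant curvature $1$. Then there is a complete smooth 4-manifold with $\Ric>0$ whose blow-downs converge to $C(N,h)$, in the pointed Gromov--Hausdorff topology and smoothly away from the vertex. In particular, $\delta_\Gamma=1$ for every $\Gamma$.

(ii) The cone $C(N,h)$ is a noncollapsed pointed Gromov--Hausdorff limit of complete smooth 4-manifolds with $\Ric\geq0$ if and only if $\Ric(h)\geq2h$.
\end{proposition}

\begin{proof}
(i) Take the path of Proposition 6, and write its lift as $\sum e^{2U_i(s)}\theta_i^2$. Choose $C_0\geq1$ with $|U_i'|,|U_i''|\leq C_0$. For small $\eta>0$ and $\tau\geq1/\eta$, define a metric of the form (2) by
\[
s=\frac{1}{\eta\tau},\qquad u_i=U_i(s),\qquad \Phi=1+2C_0^2\eta s^3 .
\]
Then $\dot s=-\eta s^2$ and $\dot\Phi=-6C_0^2\eta^2s^4$, while $\dot u_i$ and $\ddot u_i$ are $O(\eta s^2)$. From (3) we find
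\[
f^2\Ric_{00}\geq(9-3\Phi)C_0^2\eta^2s^4,\qquad f^2\Ric_{ii}\geq c_0s-O(\eta s^2).
\]
Both are positive for $0<s\leq1$ if $\eta$ is small.

The metric $h_1$ is isometric to $\mu^2g_S$ on some $S^3/\Gamma$, and $\mu<1$ by Proposition 6(iii). Choose $\delta\in(\mu,1)$ and a $\delta$-cap for $\Gamma$. After dividing $f$ by $\mu$, its collar has the form (2) with the constant link $h_1$ and with
\[
1<\delta^2/\mu^2<\Phi<1/\mu^2,\qquad \dot\Phi<0 .
\]
If $\eta$ is small, then the collar lies in $\tau<1/\eta$ and $1+2C_0^2\eta<\delta^2/\mu^2$. So we can join the two pieces, keeping the link $h_1$, by a smooth $\Phi$ with $\dot\Phi<0$. On the joining region $\lambda_i=2/\mu^2>2\Phi$, so $\Ric>0$ there by (3).

The resulting manifold is complete. As $\tau\to\infty$ we have $\Phi\to1$ and $h_s\to h$, with all derivatives in $\tau$, which gives the stated convergence. Taking $h=\delta^2g_S$ for any $\delta<1$ shows that $\delta_\Gamma=1$.

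(ii) Suppose $\Ric(h)\geq2h$. For $\mu<1$, part (i) applies to $\mu^2h$. A diagonal sequence of blow-downs, with $\mu\to1$, converges to $C(N,h)$ without collapsing.

The converse is known. A noncollapsed limit of 4-manifolds with $\Ric\geq0$ is an $RCD(0,4)$ space for its Hausdorff measure, by volume convergence \cite{CC} and the stability of this condition. The link of such a cone is an $RCD(2,3)$ space \cite{Ke}, and for a smooth link this means $\Ric(h)\geq2h$.
\end{proof}

\vskip .3cm
This proves (a) and (b). With $h=g_S$, it shows that every $\R^4/\Gamma$ is a noncollapsed limit of complete smooth manifolds with $\Ric>0$.

\subsection*{3.3 Orbifolds}

\begin{proposition}
Let $X$ be a compact connected Riemannian 4-orbifold without boundary, with isolated singularities and with $\Ric\geq K$. Then there are closed smooth 4-manifolds $M_i$ with $\Ric>K-\frac1i$ which converge to $X$ in the Gromov--Hausdorff topology, with convergence of volumes. If $K>0$, we can arrange that $\Ric>K$ on $M_i$.
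\end{proposition}

\begin{proof}
The group at an isolated singular point acts freely on $S^3$, so by Proposition 5 it has a $\delta$-cap for every $\delta<1$. Apply Proposition 4 at each singular point, with lower bound $K-\frac1i$ and with $\varepsilon=\varepsilon_i\to0$. The diameters and volumes of the removed and inserted sets tend to zero, and elsewhere the metrics converge uniformly. This gives the convergence. If $K>0$, we multiply the metric of $M_i$ by $1-\frac{1}{iK}$ for large $i$.
\end{proof}

\vskip .3cm
This proves (c). For example, for every $\Gamma$ the spherical suspension of $S^3/\Gamma$ is a noncollapsed limit of closed smooth 4-manifolds with $\Ric>3$.

\section*{4. Conclusion}

For cones over closed locally homogeneous 3-manifolds, the necessary condition $\Ric(h)\geq2h$ is also sufficient for smoothing with nonnegative Ricci curvature. Zhou's invariant $\delta_\Gamma$ equals $1$ for all groups, and isolated orbifold points are never an obstruction to being a noncollapsed Ricci limit in dimension four.

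Two questions are not settled here. First, for a link of curvature $1$ we obtain the cone as a limit of a sequence of manifolds. We do not decide for which $\Gamma$ it is the asymptotic cone of a single manifold with $\Ric\geq0$, or of a Ricci-flat one; the Ricci-flat case is the second part of Zhou's question. Second, the monotonicity (10) uses homogeneity. For a general link with $\Ric\geq2$ we do not know a path to a round metric which preserves both the volume and this bound.

\end{document}
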